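\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ev}{\mathrm{ev}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Determination of measurable inhomogeneities]{Uniqueness for the determination of measurable planar inhomogeneities by scattering measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time-harmonic inverse scattering problem for the equation
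$\Div(\sigma\nabla u)+k^2\eta u=0$ in the plane. The coefficients are real, bounded, uniformly positive and merely measurable, and $\sigma$ may be anisotropic. We prove that the far-field pattern at one arbitrary wavenumber determines the medium up to a quasiconformal change of variables and a scalar gauge, and that two wavenumbers determine it up to a bi-Lipschitz change of variables. An isotropic medium is therefore uniquely determined by two wavenumbers, and by one if either coefficient is known. This extends the theorem of Astala and P\"aiv\"arinta from zero frequency to every frequency. The proof uses no complex geometrical optics solutions. It also applies to partial boundary data and to real potentials in $L^p$ for every $p>1$.
\end{abstract}

\maketitle

\section{Introduction}

A penetrable inhomogeneity in the plane is described by a real symmetric matrix field $\sigma$ and a real function $\eta$. We assume only that they are measurable and that, for some positive constants,
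\begin{equation}\label{medium}
\lambda_0\mathbb{I}\leq\sigma\leq\lambda_1\mathbb{I},\qquad \delta_0\leq\eta\leq\delta_1,\qquad
(\sigma,\eta)=(\mathbb{I},1)\text{ outside }B_{R_0}.
\end{equation}
A plane wave with wavenumber $k>0$ and direction $d\in\SSS^1$ produces the total field $u$ that solves
\begin{equation}\label{direct}
\left\{
\begin{array}{ll}
\Div(\sigma\nabla u)+k^2\eta u=0&\text{in }\R^2\\
u=e^{\rmi kd\cdot x}+u^s&\text{in }\R^2\\
\partial_ru^s-\rmi ku^s=o(r^{-1/2})&\text{as }r=|x|\to+\infty.
\end{array}
\right.
\end{equation}
Far away one observes $u^s(r\hat x)=r^{-1/2}e^{\rmi kr}\big(u_\infty(\sigma,\eta;k,d;\hat x)+o(1)\big)$. The inverse problem is to recover $(\sigma,\eta)$ from the far-field pattern $u_\infty$.

Di Donato and Rondi \cite{DR} recently analysed a fully discrete regularized method for this problem, for coefficients that in the planar case have bounded variation. They proved that, as the noise level vanishes, the discrete minimizers accumulate only at media with the same far-field pattern as the true one. How such a medium is related to the true one is a uniqueness question, which their analysis leaves aside.

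Two separate theories bear on this question. At zero frequency, after the work of Nachman \cite{Nac}, Astala and P\"aiv\"arinta \cite{AP} proved uniqueness for measurable scalar $\sigma$. Together with Lassas \cite{ALP} they proved uniqueness up to a change of variables for measurable anisotropic $\sigma$. If the equation has a positive solution in a disc containing the inhomogeneity, one can divide by it and return to zero frequency, but such a solution exists only when $k^2$ is below the first Dirichlet eigenvalue. At an arbitrary frequency and for $\sigma=\mathbb{I}$, uniqueness is due to Bukhgeim \cite{Buk}. His method has been extended to potentials in $L^p$ with $p>2$ in \cite{BIY} and with $p>4/3$ in \cite{BTW}, and, for smoother coefficients, to partial data \cite{IUY} and to general second order operators \cite{IUY2}. These arguments differentiate $\sigma$. To our knowledge, uniqueness at an arbitrary wavenumber was not known for measurable $\sigma$, nor for $\sigma$ of bounded variation, even if $\sigma$ is scalar and $\eta\equiv1$.

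We solve the problem in the whole class \eqref{medium}. For a quasiconformal map $\Phi$ with Jacobian $J_\Phi$, let
$$
\Phi_*\sigma=\frac{D\Phi\,\sigma\,D\Phi^T}{J_\Phi}\circ\Phi^{-1},\qquad
\Phi_*\eta=\frac{\eta}{J_\Phi}\circ\Phi^{-1}.
$$
If $\Phi$ is the identity outside $B_{R_0}$, this operation does not change the far-field pattern. Our main result, Theorem~\ref{mainthm}, shows that if two media have the same far-field pattern at two wavenumbers, for directions in arbitrary open arcs, then
$$
(\sigma_2,\eta_2)=(\Phi_*\sigma_1,\Phi_*\eta_1)
$$
for some such $\Phi$, which is bi-Lipschitz. In particular two isotropic media with the same data coincide. At a single wavenumber the only further ambiguity is the multiplication of all fields by one positive function. It follows that one wavenumber determines a measurable scalar $\sigma$ when $\eta$ is known.

The theorem is a special case of a result on Green operators, Theorem~\ref{greenthm}, which also covers Cauchy data on an arbitrary boundary arc and real potentials in $L^p$, $p>1$, see Corollary~\ref{boundarycor}. In Corollary~\ref{schemecor} we deduce that, with two wavenumbers and after a normalization of coordinates, the whole family of discrete minimizers of \cite{DR} converges to the normalized true medium.

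The proof has two parts. The first is a continuation scheme. Points of the two media are matched when all fields generated by a remote source take proportional values at them, and one shows that the matched region has no boundary. This idea comes from the real-analytic theory \cite{LTU,LLS}. Its version with a potential, based on quotients of solutions, is in \cite{CLLT}. From the proof of smooth anisotropic uniqueness in dimension at least three in \cite{OAI1} we borrow the idea of transferring local solutions from one medium to the other near a boundary point of the matched region. We construct this transfer by quantitative Runge approximation, as in \cite{RS}. Working locally has the advantage that a positive solution always exists.

The second part is the new one. We must show that the transfer is a change of variables, and for measurable coefficients the estimates of the smooth theory are not available. We use topology instead. A solution and its conjugate form a quasiregular map $f$. We prove that if $f$ is deformed through local homeomorphisms, and stays close to the identity away from the boundary point, then its transfer keeps the form $f\circ\Psi$, with $\Psi$ quasiconformal of controlled distortion. By Runge's theorem such maps can approximate, off a slit, the field of a point source placed in the unknown region. The approximations are very large near the slit, but the maps $\Psi$ stay in a compact family. In the limit a point source in the first medium corresponds to a point source in the second.

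The paper is organized as follows. Section~\ref{prelsec} contains the tools from planar elliptic theory. In Section~\ref{localsec} we prove the local result, Theorem~\ref{localthm}. In Section~\ref{mainsec} we carry out the continuation and derive the uniqueness theorems.

\section{Notation and preliminaries}\label{prelsec}

We identify $\R^2$ with $\C$ and write $\widehat\C$ for the Riemann sphere. The open disc with center $z$ and radius $r$ is $B_r(z)$, and $B_r=B_r(0)$. A \emph{domain} is a connected open set. The subscript $comp$ indicates compact support.

\subsection{Quasiregular maps}

Quasiregular and quasiconformal maps are always sense-preserving. We use the following facts, for which we refer to \cite{AIM}.

\begin{enumerate}[(Q1)]
\item A $K$-quasiregular map is a $K$-quasiconformal map followed by a holomorphic function (Sto\"ilow factorization). Hence a nonconstant quasiregular map has isolated branch points and obeys the maximum principle, the argument principle and Rouch\'e's theorem. Isolated singularities of bounded quasiregular maps are removable.

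\item Uniformly bounded $K$-quasiregular maps form a normal family, and their limits are $K$-quasiregular.

\item Quasiconformal maps and their inverses are locally H\"older continuous and locally quasisymmetric, and they preserve null sets and $H^1_{loc}$. A sense-preserving homeomorphism with bounded linear dilatation is quasiconformal.

\item Let $|\mu|\leq\kappa<1$ be supported in a fixed disc. The \emph{principal solution} $\varphi=z+O(1/z)$ of $\varphi_{\bar z}=\mu\varphi_z$ is a quasiconformal homeomorphism of $\C$. These maps form a compact family for locally uniform convergence. They and their inverses are bounded in $W^{1,s}_{loc}$ for some $s>2$, so both send bounded sets of small measure to sets of uniformly small measure. If $\mu_n\to\mu$ in measure, then $\varphi_n\to\varphi$ in $W^{1,s}_{loc}$.
\end{enumerate}

\subsection{Elliptic equations and gauge transformations}

An operator $L=\Div(\sigma\nabla\,\cdot\,)+q$ on a planar open set is \emph{admissible} if $\sigma$ is measurable, real, symmetric, bounded and uniformly elliptic, and $q$ is real and belongs to $L^p_{loc}$ for some $p>1$. Unless otherwise stated, a \emph{solution} is a real $H^1_{loc}$ weak solution of $Lu=0$. We use freely the Caccioppoli inequality and the local boundedness and H\"older estimates \cite[Chapter~8]{GT}.

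Every point has a neighbourhood with a positive solution $w$. Indeed, on a small disc the solution with boundary value $1$ is uniformly close to $1$. The Caccioppoli inequality shows that multiplication by $w$ or $1/w$ is continuous on $H^1_{loc}$, and
\begin{equation}\label{ground}
wL(wv)=\Div(w^2\sigma\nabla v).
\end{equation}

If $\Div(\sigma\nabla u)=0$, then locally $u$ has a \emph{conjugate} $v$, whose gradient is $\sigma\nabla u$ rotated by $\pi/2$. We then call $f=u+\rmi v$ a \emph{$\sigma$-holomorphic} map. These maps form a real vector space, closed under locally uniform convergence, and they are $K$-quasiregular with $K$ depending only on the ellipticity bounds \cite[Chapter~16]{AIM}. If $\Phi$ is quasiconformal, then $f\circ\Phi^{-1}$ is $\Phi_*\sigma$-holomorphic.

Let $u$ and $h$ solve $\Div(\sigma\nabla\,\cdot\,)=0$ in an annulus $A$. The field $\sigma(h\nabla u-u\nabla h)$ is divergence free, and its outward flux is
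$$
[u,h]_A=\int_A\sigma(u\nabla h-h\nabla u)\cdot\nabla\vartheta,
$$
where $\vartheta$ is any smooth function equal to $1$ near the inner circle and to $0$ near the outer one. In particular $[u,1]_A$ is the period of the conjugate of $u$. If the radii of $A$ are $t$ and $2t$, then
\begin{equation}\label{flux}
|[u,h]_A|\leq Ct^{-2}\|u\|_{L^2(A)}\|h\|_{L^2(A)}.
\end{equation}

\begin{defi}\label{gaugedef}
Let $L_j=\Div(\sigma_j\nabla\,\cdot\,)+q_j$ be admissible on $W_j$, $j=1,2$. A \emph{gauge transformation} from $L_1$ to $L_2$ is a pair $(\Phi,c)$, where $\Phi:W_1\to W_2$ is a locally quasiconformal homeomorphism and $c$ is a positive continuous function on $W_1$, with the following property. For every $x\in W_1$ there are positive solutions $w_1$ of $L_1$ near $x$ and $w_2$ of $L_2$ near $\Phi(x)$ such that
$$
w_1=c\,(w_2\circ\Phi)\quad\text{and}\quad\Phi_*(w_1^2\sigma_1)=w_2^2\sigma_2.
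$$
\end{defi}

\begin{lem}\label{gaugelem}
Let $(\Phi,c)$ be a gauge transformation. Then $Pv=c\,(v\circ\Phi)$ defines an isomorphism from $H^1_{loc}(W_2)$ onto $H^1_{loc}(W_1)$, and $L_2=P^*L_1P$. Moreover $c\in H^1_{loc}(W_1)$ and
\begin{equation}\label{gauge}
\sigma_2=\Phi_*(c^2\sigma_1),\qquad
\Div(\sigma_1\nabla c)+q_1c=c^{-1}(q_2\circ\Phi)J_\Phi.
\end{equation}
If $\lambda_0\mathbb{I}\leq\sigma_j\leq\lambda_1\mathbb{I}$, then $\Phi$ is $(\lambda_1/\lambda_0)$-quasiconformal and
\begin{equation}\label{cbound}
(\lambda_0/\lambda_1)^{1/2}\leq c\leq(\lambda_1/\lambda_0)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Locally $Pv=w_1\big((v/w_2)\circ\Phi\big)$, so the assertions on $P$ follow from \eqref{ground} and a change of variables in the Dirichlet integral. The first identity in \eqref{gauge} is immediate. The second is $L_21=P^*L_1c$, tested with $P^{-1}\psi$ for $\psi\in C^\infty_0(W_1)$. By the first identity, $D\Phi$ is almost everywhere a multiple of $(\sigma_2\circ\Phi)^{1/2}R\,\sigma_1^{-1/2}$ with $R$ orthogonal, and $\det\sigma_2\circ\Phi=c^4\det\sigma_1$. This gives the two bounds.
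\end{proof}

\subsection{Propagation of smallness and Runge approximation}

The point of the next lemma is that the exponent can be taken as close to $1$ as we wish.

\begin{lem}\label{twoconst}
Let $\sigma$ be uniformly elliptic in $B_r$, and let $U$ be a domain with $0\in\overline U$ and $U\not\subset B_r$. For every $\theta\in(0,1)$ there exist $a\in(0,r/4)$, a compact set $E\subset U\cap B_r$ and a constant $C$ such that
$$
\sup_{B_a}|u|\leq C\|u\|_{L^2(E)}^{\theta}\|u\|_{L^2(B_r)}^{1-\theta}
\quad\text{whenever }\Div(\sigma\nabla u)=0\text{ in }B_r.
$$
\end{lem}

\begin{proof}
Given $a$, choose an arc $\gamma\subset U\cap\overline{B_{r/4}}$ from $B_a$ to $\partial B_{r/4}$ and a compact neighbourhood $E\subset U\cap B_r$ of $\gamma$. Let $f=u+\rmi v$ be $\sigma$-holomorphic, with $v=0$ at a point of $\gamma$. Interior estimates give $|f|\leq C\|u\|_{L^2(E)}$ on $\gamma$ and $|f|\leq C\|u\|_{L^2(B_r)}$ on $B_{r/2}$.

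Write $f=h\circ\chi$, where $h$ is holomorphic and $\chi$ is a $K$-quasiconformal map of $B_{r/2}$ onto $B_1$ with $\chi(0)=0$. By Mori's theorem \cite{AIM}, $\chi(B_a)\subset B_t$ with $t=16(2a/r)^{1/K}$, and $\chi(\gamma)$ joins $B_t$ to the exterior of a disc $B_{t_0}$, where $t_0>0$ depends on $K$ only. By Beurling's projection theorem, the harmonic measure of $\chi(\gamma)$ in $B_1$ is at least $\theta$ on $B_t$ as soon as $a/r$ is small in terms of $K$ and $\theta$. The two-constants theorem for $h$ gives the result. For these two theorems see \cite[Chapter~4]{Ran}.
\end{proof}

We also need the usual form of propagation of smallness. Let $L$ be admissible in a domain $Y$, let $O\Subset Y$ be a disc and let $E\subset Y$ be compact. Then there are a compact set $E'\subset Y$, $\theta\in(0,1)$ and $C$ such that every solution in $Y$ satisfies
\begin{equation}\label{propagation}
\|u\|_{L^2(E)}\leq C\|u\|_{L^2(O)}^\theta\|u\|_{L^2(E')}^{1-\theta}.
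\end{equation}
In fact, the points having a neighbourhood $E$ for which such an estimate holds form an open set containing $O$. By \eqref{ground} and Lemma~\ref{twoconst}, a component of this set has no boundary point in $Y$. In particular, admissible operators have the unique continuation property.

\begin{defi}
A \emph{Green operator} for an admissible operator $L$ in a domain $X$ is a continuous linear map $G:H^{-1}_{comp}(X)\to H^1_{loc}(X)$, between real spaces, such that $LGF=F$ and $\langle F',GF\rangle=\langle F,GF'\rangle$ for all $F,F'$. We say that $G$ \emph{vanishes at the boundary} if, for every $F\in L^2_{comp}(X)$, $GF(x)\to0$ as $x$ leaves every compact subset of $X$.
\end{defi}

A Green operator restricts to a Green operator in any subdomain. The following lemma is proved by the duality argument of \cite{RS}.

\begin{lem}\label{runge}
Let $G$ be a Green operator for $L$ in $X$. Let $E\subset X$ be compact with $X\setminus E$ connected, let $V\subset X$ be an open neighbourhood of $E$, and let $O\Subset X\setminus E$ be a disc. There exist $C,\gamma>0$ such that, for every solution $u\in L^2(V)$ and every $\delta\in(0,1]$, some $F\in L^2(O)$ satisfies
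$$
\|u-GF\|_{L^2(E)}\leq\delta\|u\|_{L^2(V)},\qquad
\|F\|_{L^2(O)}\leq C\delta^{-\gamma}\|u\|_{L^2(V)}.
$$
\end{lem}

\begin{proof}
Assume $\|u\|_{L^2(V)}=1$ and fix $\vartheta\in C_0^\infty(V)$ equal to $1$ near $E$. For $h\in L^2(E)$, the function $v=Gh$ is a solution in $X\setminus E$, and
$$
\int_Euh=\langle Lv,\vartheta u\rangle=\int\sigma(v\nabla u-u\nabla v)\cdot\nabla\vartheta.
$$
By the Caccioppoli inequality, \eqref{propagation} in $X\setminus E$, and Young's inequality,
$$
\Big|\int_Euh\Big|\leq C\|Gh\|_{L^2(O)}^\theta\|h\|_{L^2(E)}^{1-\theta}
\leq\delta\|h\|_{L^2(E)}+C\delta^{-\gamma}\|Gh\|_{L^2(O)}.
$$
Apply the Hahn--Banach theorem on the graph of $h\mapsto Gh|_O$. It gives $e\in L^2(E)$ and $F\in L^2(O)$, with norms at most $\delta$ and $C\delta^{-\gamma}$, such that $\int uh=\int eh+\int F\,Gh$ for all $h$. Since $G$ is symmetric, $u=e+GF$ on $E$.
\end{proof}

\subsection{Scattering problems}

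Let $(\sigma,\eta)$ satisfy \eqref{medium} and let $L=\Div(\sigma\nabla\,\cdot\,)+k^2\eta$. By Rellich's lemma, unique continuation and the Fredholm alternative, problem \eqref{direct} has a unique complex solution. For the same reason $Lu=F$ has a unique radiating solution $\mathcal RF$ for every $F\in H^{-1}_{comp}(\R^2)$, see \cite{CK}. Green's formula shows that $\mathcal R$ is symmetric for the bilinear pairing. Therefore $G=\Re\mathcal R$ is a Green operator in $\R^2$, and it vanishes at the boundary because radiating solutions decay.

\begin{lem}\label{farlem}
Suppose that two media satisfying \eqref{medium} have the same far-field pattern at the wavenumber $k$, for all $d$ in an open arc and all $\hat x$ in an open arc. Then $G_1F=G_2F$ outside $\overline{B_{R_0}}$ for every $F\in L^2_{comp}(\R^2\setminus\overline{B_{R_0}})$.
\end{lem}

\begin{proof}
The far-field pattern is analytic in $\hat x$ and, by reciprocity, in $d$. So the two patterns agree for all directions, and by Rellich's lemma the total fields $u_j(d;\cdot)$ agree outside $\overline{B_{R_0}}$. By Green's formula, the far-field pattern of $\mathcal R_jF$ at $\hat x$ is a fixed multiple of $\int F\,u_j(-\hat x;\cdot)$, which does not depend on $j$. We conclude by applying Rellich's lemma to $\mathcal R_1F-\mathcal R_2F$.
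\end{proof}

\section{Matching of point sources near a known region}\label{localsec}

Throughout this section $B$ is a disc centered at $0$ and
$$
A_j=\Div(\sigma_j\nabla\,\cdot\,),\qquad\sigma_j=\mathrm{diag}(1,\alpha_j),\qquad j=1,2,
$$
where $\alpha_j$ is measurable in $B$ and lies between two positive constants. We shall see that every admissible operator takes this form after a local gauge transformation. A map $f=u+\rmi v$ is $\sigma_j$-holomorphic when $\partial_2v=\partial_1u$ and $\partial_1v=-\alpha_j\partial_2u$, that is, when
\begin{equation}\label{beltrami}
f_{\bar z}=\frac{\mu_j}{2}\big(f_z-\overline{f_z}\big),\qquad
\mu_j=\frac{\alpha_j-1}{\alpha_j+1},\qquad|\mu_j|\leq\kappa<1.
\end{equation}
Such maps are $K$-quasiregular with $K=(1+\kappa)/(1-\kappa)$. The identity map is $\sigma_j$-holomorphic for both values of $j$.

We fix a domain $U\subset B$ with $0\in\overline U$, and Green operators $G_j$ for $A_j$ in $B$. We assume that
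\begin{equation}\label{localhyp}
\sigma_1=\sigma_2\text{ in }U,\qquad G_1F=G_2F\text{ in }U\quad\text{for every }F\in H^{-1}_{comp}(U).
\end{equation}

We begin by transferring regular solutions.

\begin{lem}\label{transfer}
Let $B_r\Subset B$ and $U\not\subset\overline{B_r}$. There exist $a=a(r)\in(0,r/2)$ and $C$ such that the following holds for $\{i,j\}=\{1,2\}$. For every solution $u\in L^2(B_r)$ of $A_i$ there is a unique solution $T_ju$ of $A_j$ in $B_a$ that equals $u$ in $U\cap B_a$. Moreover $\sup_{B_a}|T_ju|\leq C\|u\|_{L^2(B_r)}$.
\end{lem}

\begin{proof}
Uniqueness, and hence linearity, follows from unique continuation. Assume $\|u\|_{L^2(B_r)}=1$. Apply Lemma~\ref{runge} to $G_i$ with $E=\overline{B_{r/2}}$, $V=B_r$, a disc $O\Subset U\setminus\overline{B_r}$ and $\delta=2^{-n}$, $n\geq0$. Call the resulting sources $F_n$. The function $G_j(F_{n+1}-F_n)$ is a solution of $A_j$ in $B_{r/2}$, with $L^2$ norm at most $C2^{\gamma n}$. By \eqref{localhyp}, its norm in $L^2(U\cap B_{r/2})$ is at most $2^{1-n}$. We use Lemma~\ref{twoconst} in $B_{r/2}$, with $\theta>\gamma(1-\theta)$. It shows that $G_jF_n$ converges uniformly in some $B_a$ to a solution bounded by a fixed constant. In $U\cap B_a$ the limit is $u$.
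\end{proof}

We now fix such an $r$ and set
$$
\varrho=a(r)/4,\qquad b=a(\varrho/4)/4,\qquad\text{so that}\quad 32b<\varrho<r/8.
$$
We also fix an arbitrary point $\zeta\in B_b$, where the point source will be placed. We choose $z_0$ and $\varepsilon>0$ so that the discs $\Delta_m=B_{m\varepsilon}(z_0)$, $m=1,\ldots,5$, satisfy
$$
\overline{\Delta_5}\subset(U\cap B_b)\setminus\{\zeta\}.
$$
In particular $\varepsilon<b/5$.

Next we transfer solutions that are singular near $z_0$. It is essential that the right-hand side of \eqref{farbound} below does not involve the values of $f$ in $B_{2b}$.

\begin{lem}\label{singular}
Let $f$ be bounded and $\sigma_1$-holomorphic in $B_r\setminus\overline{\Delta_2}$. There is a unique $\sigma_2$-holomorphic map $Sf$ in $B_{4\varrho}\setminus\overline{\Delta_3}$ that equals $f$ in $\Delta_5\setminus\overline{\Delta_3}$. The operator $S$ is real linear, it is continuous from uniform to locally uniform convergence, and it fixes the identity map. Furthermore,
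\begin{equation}\label{farbound}
\sup_{\varrho/2\leq|z|\leq\varrho}|Sf|\leq C\sup_{B_r\setminus B_{2b}}|f|.
\end{equation}
\end{lem}

\begin{proof}
Uniqueness follows from unique continuation. It implies that $S$ is linear and fixes the identity.

Let $u=\Re f$. Let $\tilde u$ be the product of $u$ with a fixed smooth function that vanishes near $\overline{\Delta_2}$ and equals $1$ near $\C\setminus\Delta_3$. Then $F=A_1\tilde u$ has compact support in $\Delta_3$, and $u_0=\tilde u-G_1F$ is a solution of $A_1$ in $B_r$. Set
$$
u'=G_2F+T_2u_0\quad\text{in }B_{4\varrho}.
$$
This is a solution of $A_2$ outside $\overline{\Delta_3}$, and by \eqref{localhyp} it equals $\tilde u$ in $U\cap B_{4\varrho}$. Its conjugate has the same period around $\Delta_3$ as $\Im f$, namely zero. A suitable choice of the additive constant thus gives $Sf$, with real part $u'$. Every step of this construction is continuous in $f$.

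Let $M$ be the supremum on the right of \eqref{farbound}. If $h$ is a solution of $A_1$ in $B_{4b}$, then $\langle F,h\rangle=[u,h]_{B_{4b}\setminus\overline{B_{2b}}}$. By \eqref{flux},
\begin{equation}\label{Fbound}
|\langle F,h\rangle|\leq CM\|h\|_{L^2(B_{4b})}.
\end{equation}
Take $h=G_1\psi$ with $\psi\in L^2(B_r\setminus B_{4b})$. By symmetry we find $\|G_1F\|_{L^2(B_r\setminus B_{4b})}\leq CM$. The same bound then holds for $u_0$, and by the maximum principle $\|u_0\|_{L^2(B_r)}\leq CM$. Hence $|T_2u_0|\leq CM$.

Now let $\Sigma=B_{2\varrho}\setminus\overline{B_{\varrho/4}}$ and $\psi\in L^2(\Sigma)$. Since $G_2\psi$ is a solution of $A_2$ in $B_{\varrho/4}$, its transfer $T_1G_2\psi$ is defined in $B_{4b}$ and agrees with $G_2\psi$ near the support of $F$. By \eqref{Fbound},
$$
|\langle\psi,G_2F\rangle|=|\langle F,G_2\psi\rangle|=|\langle F,T_1G_2\psi\rangle|\leq CM\|\psi\|_{L^2(\Sigma)}.
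$$
We obtain $\|u'\|_{L^2(\Sigma)}\leq CM$, so the oscillation of $Sf$ on $\{\varrho/2\leq|z|\leq\varrho\}$ is at most $CM$. Finally, $U\setminus\overline{\Delta_3}$ is connected, so it contains a path that runs from $\Delta_5$ to $\partial B_\varrho$ within $\overline{B_\varrho}$. Near this path $f$ and $Sf$ have the same derivatives. Hence $Sf=f$ at its endpoint, and \eqref{farbound} follows.
\end{proof}

We now approximate a logarithmic singularity by locally univalent functions. The device of applying Runge's theorem to the logarithm of the derivative is classical, see for instance \cite{GN}.

Let $I\subset B_b$ be the segment from $z_0$ to $\zeta$, and let $N_\delta$ be its open $\delta$-neighbourhood. We say that a rational function $Q$ is \emph{$\delta$-small} if it has no pole other than $z_0$, $Q(z)=O(z^{-2})$ at infinity, and $|Q|\leq\delta$ outside $N_\delta$. No bound is imposed inside $N_\delta$. For such a $Q$ we put
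$$
H_Q(z)=z+\int_\infty^z\big(e^{Q(\xi)}-1\big)\,d\xi.
$$
The integrand has no residue, so $H_Q$ is single-valued and holomorphic in $\C\setminus\{z_0\}$. Its derivative $e^Q$ never vanishes.

\begin{lem}\label{Qlem}
For every $\delta>0$ there are $\delta$-small functions $Q_n$ such that $H_{Q_n}$ converges locally uniformly in $\C\setminus I$ to a function $H$ with the following property. The derivative $H'$ extends holomorphically to $\C\setminus\{z_0,\zeta\}$ and has a simple pole with residue $1$ at $\zeta$.
\end{lem}

\begin{proof}
Let $\ell(z)=\log\frac{z-z_0}{z-\zeta}$ on $\widehat\C\setminus I$, with $\ell(\infty)=0$. The complement of the compact set $(\widehat\C\setminus N_\delta)\cup\{\zeta\}$ is connected and contains $z_0$. In Runge's theorem one may match finitely many values and derivatives exactly. Thus there is a rational function $R$, with no pole other than $z_0$, such that
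$$
|R-\ell|\leq\delta/2\text{ outside }N_\delta,\qquad R-\ell=O(z^{-2}),\qquad e^{R(\zeta)}=\zeta-z_0.
$$
There are also rational functions $R_n$, with no pole other than $z_0$, such that $R_n-\ell=O(z^{-2})$ and $R_n\to\ell$ locally uniformly in $\widehat\C\setminus I$. For large $n$ the function $Q_n=R_n-R$ is $\delta$-small. The limit $H$ satisfies $H'=\frac{z-z_0}{z-\zeta}e^{-R}$.
\end{proof}

Let $\mathcal Q$ be the class of $K^2$-quasiregular maps $\Psi:B_\varrho\to\C$ such that
$$
\Psi(z)=z\text{ in }\Delta_4,\qquad|\Psi(z)-z|\leq2b\text{ for }\varrho/2\leq|z|<\varrho.
$$
By the maximum principle and (Q2), $\mathcal Q$ is compact for locally uniform convergence. By the argument principle, every $\Psi\in\mathcal Q$ takes each value in $B_{\varrho-2b}$ exactly once. Consequently
\begin{equation}\label{Psi}
\Psi\text{ is injective in }B_{3\varrho/4},\qquad
\Psi(B_\varrho\setminus\Delta_4)\subset Z:=\overline{B_{2\varrho}}\setminus\Delta_4.
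\end{equation}
The next lemma is the main step of the paper.

\begin{lem}\label{keylem}
There is $\delta>0$ such that for every $\delta$-small $Q$ one can find $\Psi\in\mathcal Q$ and a $K$-quasiconformal homeomorphism $\varphi$ of $\C$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $\varphi$ is conformal outside $\overline{B_r}$, $\varphi(\zeta)=\zeta$, and $|\varphi(z)-z|\leq\varepsilon$ in $\C$.
\item $f=H_Q\circ\varphi$ is $\sigma_1$-holomorphic in $B_r\setminus\overline{\Delta_2}$.
\item $Sf=f\circ\Psi$ in $B_\varrho\setminus\Delta_4$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1. A connected family of solutions.}
Let $\mu=\mu_1$ in $B_r$ and $\mu=0$ elsewhere. Let $\beta:\C\to[0,1]$ be continuous, equal to $0$ near $z_0$ and to $1$ outside $\Delta_1$. The function $e_t=\exp(-2\rmi t\beta\Im Q)$ is unimodular and is continuous in $(t,z)\in[0,1]\times\C$. We want to solve
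\begin{equation}\label{nonlinear}
\varphi_{\bar z}=\frac\mu2\big(\varphi_z-(e_t\circ\varphi)\,\overline{\varphi_z}\big),\qquad
\varphi(\zeta)=\zeta,\qquad\varphi(z)=z+O(1).
\end{equation}
Let $\mathcal C$ and $\mathcal B$ be the Cauchy and Beurling transforms, and fix $s>2$ with $\kappa\|\mathcal B\|_{L^s\to L^s}<1$. For $t\in[0,1]$ and $\psi\in C(\overline{B_r},\C)$, the contraction principle gives a unique $\omega\in L^s(B_r,\C)$ such that
\begin{equation}\label{omega}
\omega=\frac\mu2(1-e_t\circ\psi)+\frac\mu2\big(\mathcal B\omega-(e_t\circ\psi)\,\overline{\mathcal B\omega}\big).
\end{equation}
It depends continuously on $(t,\psi)$, and $\|\omega\|_{L^s}\leq C\|1-e_t\circ\psi\|_{L^s(B_r)}$. Put
$$
\mathcal T(t,\psi)(z)=z+\mathcal C\omega(z)-\mathcal C\omega(\zeta).
$$
This function solves a Beltrami equation with coefficient bounded by $\kappa$ and supported in $\overline{B_r}$. So it is a principal solution plus a uniformly bounded constant. In particular, $\mathcal T$ is a continuous map from $[0,1]\times C(\overline{B_r},\C)$ into a compact subset of $C(\overline{B_r},\C)$.

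By the continuation theorem of Leray and Schauder \cite{LS}, the set of pairs $(t,\varphi)$ with $\varphi=\mathcal T(t,\varphi)$ contains a connected set $\mathcal K$ that meets both $\{t=0\}$ and $\{t=1\}$. These pairs solve \eqref{nonlinear}. For $t=0$ we have $\omega=0$, so $\varphi$ is the identity.

\smallskip
\emph{Step 2. Choice of $\delta$.}
For $(t,\varphi)\in\mathcal K$ we have
$$
\sup_\C|\varphi-z|\leq C\|\omega\|_{L^s}\leq C\big(\delta+|\varphi^{-1}(N_\delta)|^{1/s}\big).
$$
By (Q4), this tends to $0$ with $\delta$, uniformly in $Q$ and $(t,\varphi)$. If $\delta<b/4$, then $N_\delta\subset B_{5b/4}$, and the Schwarz lemma gives $|Q(z)|\leq\delta(5b/4)^2|z|^{-2}$ outside $B_{5b/4}$. Hence $|H_{tQ}(z)-z|\leq C\delta$ there.

For small $\delta$, property (a) therefore holds on $\mathcal K$, and $\varphi$ maps the complement of $\Delta_2$ into the complement of $\Delta_1$. On the latter set $e_t=\overline{H_{tQ}'}/H_{tQ}'$. By the chain rule and \eqref{nonlinear},
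$$
f=H_{tQ}\circ\varphi
$$
solves \eqref{beltrami} with $j=1$ in $B_r\setminus\overline{\Delta_2}$, where it is a bounded local homeomorphism. Let $g=Sf$. Both $f$ and $g$ depend continuously on $(t,\varphi)\in\mathcal K$. By the preceding bounds and by \eqref{farbound}, applied to $f-z$, we can fix $\delta$ independently of $Q$ so that, on the whole of $\mathcal K$,
\begin{equation}\label{close}
|f(z)-z|\leq b\text{ for }|z|\geq2b,\qquad|g(z)-z|\leq b\text{ for }\varrho/2\leq|z|\leq\varrho.
\end{equation}

\smallskip
\emph{Step 3. Continuation of the factorization.}
Let $\mathcal K'$ be the set of elements of $\mathcal K$ for which $g=f\circ\Psi$ in $B_\varrho\setminus\Delta_4$ with some $\Psi\in\mathcal Q$. At $t=0$ both $f$ and $g$ are the identity, so $\mathcal K'$ is not empty. It is closed by \eqref{Psi} and the compactness of $\mathcal Q$. We show that it is open in $\mathcal K$.

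Let $f,g,\Psi$ correspond to an element of $\mathcal K'$. Since $f$ is a local homeomorphism near the compact set $Z$, there are $\tau\in(0,\varepsilon)$ and $m>0$ such that, for every $\xi\in Z$, $f$ is injective on $\overline{B_\tau(\xi)}$ and $|f-f(\xi)|\geq m$ on $\partial B_\tau(\xi)$. Let $\tilde f,\tilde g$ correspond to an element of $\mathcal K$ so close to the given one that
$$
|\tilde f-f|<m/3\text{ in }B_r\setminus\overline{\Delta_2},\qquad
|\tilde g-g|<m/3\text{ in }B_\varrho\setminus\Delta_4.
$$
For $z\in B_\varrho\setminus\Delta_4$, compare $\tilde f-\tilde g(z)$ with $f-f(\Psi(z))$ on $\partial B_\tau(\Psi(z))$. By Rouch\'e's theorem there is exactly one point $\tilde\Psi(z)\in B_\tau(\Psi(z))$ such that $\tilde f(\tilde\Psi(z))=\tilde g(z)$.

The map $\tilde f$ is a local homeomorphism. By the uniqueness just proved, $\tilde\Psi$ is locally the composition of $\tilde g$ with a local inverse of $\tilde f$. Thus it is $K^2$-quasiregular. Near $\partial\Delta_4$ we have $\tilde g=\tilde f$ and $|\Psi(z)-z|<\tau$, so $\tilde\Psi(z)=z$ there, and we extend $\tilde\Psi$ by the identity to $\Delta_4$. If $\varrho/2\leq|z|<\varrho$, then $|\tilde\Psi(z)|\geq\varrho/2-2b-\tau>2b$, and \eqref{close} gives
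$$
|\tilde\Psi(z)-z|\leq|\tilde\Psi(z)-\tilde f(\tilde\Psi(z))|+|\tilde g(z)-z|\leq2b.
$$
Hence $\tilde\Psi\in\mathcal Q$, and $\mathcal K'$ is open. It follows that $\mathcal K'=\mathcal K$, and any element with $t=1$ proves the lemma.
\end{proof}

We can now pass to the limit.

\begin{theorem}\label{localthm}
Assume \eqref{localhyp}. For every $\zeta\in B_b$ there exists $\zeta'\in B_{\varrho/2}$ such that
$$
h_1(\zeta)=h_2(\zeta')
$$
whenever $h_j$ is a solution of $A_j$ in $B$, $j=1,2$, and $h_1=h_2$ in $U$.
\end{theorem}

\begin{proof}
Take $\delta$ from Lemma~\ref{keylem}, and $Q_n$ and $H$ from Lemma~\ref{Qlem}. We obtain maps $\varphi_n$ and $\Psi_n$ such that, in $Y=B_{3\varrho/4}\setminus\overline{\Delta_4}$,
$$
f_{1,n}=H_{Q_n}\circ\varphi_n\quad\text{and}\quad f_{2,n}=Sf_{1,n}=H_{Q_n}\circ\varphi_n\circ\Psi_n
$$
are respectively $\sigma_1$- and $\sigma_2$-holomorphic. They coincide in $\Delta_5\setminus\overline{\Delta_4}$. Let $A=B_{3\varrho/4}\setminus\overline{B_{\varrho/2}}$. The flux $[\Re f_{j,n},h_j]_A$ can be computed on $\Delta_5\setminus\overline{\Delta_4}$, where none of its ingredients depends on $j$. Therefore
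\begin{equation}\label{equalflux}
[\Re f_{1,n},h_1]_A=[\Re f_{2,n},h_2]_A,
\end{equation}
each flux being taken with the corresponding $\sigma_j$.

Along a subsequence, $\varphi_n\to\varphi$ and $\Psi_n\to\Psi\in\mathcal Q$ locally uniformly, where $\varphi$ is quasiconformal and satisfies (a) of Lemma~\ref{keylem}. Set
$$
\chi_1=\varphi,\qquad\chi_2=\varphi\circ\Psi,\qquad\zeta_1=\zeta,\qquad\zeta_2=\Psi^{-1}(\zeta)\in B_{\varrho/2}\setminus\overline{\Delta_4}.
$$
By \eqref{Psi}, $\chi_j$ is a quasiconformal embedding of $Y$ that omits $z_0$. It sends $\zeta_j$ to $\zeta$, and $\chi_j(A)$ does not meet $I$. Moreover $f_{j,n}\to H\circ\chi_j$ locally uniformly in $Y\setminus\chi_j^{-1}(I)$. So $H\circ\chi_j$ solves \eqref{beltrami} in that set.

The periods of $H'$ around $\zeta$ and $z_0$ are $2\pi\rmi$ and $-2\pi\rmi$. Hence $\Re H$ extends to a single-valued harmonic function in $\C\setminus\{z_0,\zeta\}$. We put $u_j=\Re H\circ\chi_j$ in $Y\setminus\{\zeta_j\}$. If $\tilde H$ is a local primitive of $H'$, then $\tilde H\circ\chi_j$ is quasiregular, and it solves \eqref{beltrami} off $\chi_j^{-1}(I)$. This set has measure zero, so $\tilde H\circ\chi_j$ is $\sigma_j$-holomorphic also across the slit. We conclude that $u_j$ is a solution of $A_j$ in the whole of $Y\setminus\{\zeta_j\}$, and that its conjugate has period $2\pi$ around $\zeta_j$.

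By the H\"older continuity of $\chi_j^{-1}$, we have $u_j(z)=O(|\log|z-\zeta_j||)$ near $\zeta_j$. Since $h_j$ is H\"older continuous, \eqref{flux} shows that the flux $[u_j,h_j-h_j(\zeta_j)]$ vanishes on small annuli around $\zeta_j$. On those annuli, then, $[u_j,h_j]=2\pi h_j(\zeta_j)$. Let $A'\subset\Delta_5$ be an annulus with inner circle $\partial\Delta_4$, so thin that its closure does not contain $\zeta_2$. Then
$$
[u_j,h_j]_A=[u_j,h_j]_{A'}+2\pi h_j(\zeta_j).
$$
The left-hand side does not depend on $j$, by \eqref{equalflux} and \eqref{flux}. Neither does the flux through $A'$, because $u_1=u_2$ almost everywhere in $A'$. Thus $h_1(\zeta_1)=h_2(\zeta_2)$. The point $\zeta'=\zeta_2$ was chosen independently of $h_1$ and $h_2$.
\end{proof}

It remains to see that such a correspondence of points preserves the coefficients.

\begin{lem}\label{recognition}
Let $\Theta$ be a continuous injective map from a neighbourhood of $0$ into $B$, equal to the identity at the points of $U$. Suppose that $h\circ\Theta$ is a solution of $A_1$ for every local solution $h$ of $A_2$. Then, near $0$, $\Theta$ is quasiconformal and $\Theta_*\sigma_1=\sigma_2$.
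\end{lem}

\begin{proof}
Let $D_1$ be a small disc centered at $0$. Then $D_2=\Theta(D_1)$ is a Jordan domain. Let $\Gamma_j(x,y)$ be the Dirichlet Green function of $-A_j$ in $D_j$. It is positive and symmetric, it tends to $+\infty$ at the pole and it vanishes continuously on $\partial D_j$, see \cite{LSW}.

The function $\Gamma_2(\Theta(\cdot),\Theta(y))$ is a positive solution of $A_1$ in $D_1\setminus\{y\}$ that vanishes on $\partial D_1$. By the Harnack inequality on small circles around $y$ and the maximum principle, every such solution is comparable to $\Gamma_1(\cdot,y)$. Subtracting the largest multiple of $\Gamma_1(\cdot,y)$ that lies below it, we see that it is equal to that multiple. By symmetry the multiple does not depend on $y$, so
$$
\Gamma_2(\Theta(x),\Theta(y))=m\,\Gamma_1(x,y)\quad\text{for a constant }m>0.
$$

The conjugate of $-2\pi\Gamma_j(\cdot,y)$ has period $2\pi$ around $y$. By exponentiation and (Q1), $e^{-2\pi\Gamma_j(\cdot,y)}=|\chi_{j,y}|$ near $y$, where $\chi_{j,y}$ is $K$-quasiconformal and $\chi_{j,y}(y)=0$. Thus $|\chi_{2,\Theta(y)}\circ\Theta|=|\chi_{1,y}|^m$. By quasisymmetry, the linear dilatation of $\Theta$ at $y$ is bounded in terms of $K$ and $m$. Since $\Theta$ is the identity on an open set, it preserves orientation. So it is quasiconformal in $D_1$.

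The tensor $\sigma'=(\Theta^{-1})_*\sigma_2$ is therefore uniformly elliptic, and its Green function in $D_1$ is $m\Gamma_1$. Hence the symmetric tensors $m\sigma'$ and $\sigma_1$ have the same Dirichlet form on $H_0^1(D_1)$, and so they coincide. In $U$ we have $\sigma'=\sigma_1$, which gives $m=1$.
\end{proof}

\section{The uniqueness result}\label{mainsec}

We first show that the restriction of a Green operator to one disc determines both the domain and the operator.

\begin{theorem}\label{greenthm}
For $j=1,2$, let $L_j=\Div(\sigma_j\nabla\,\cdot\,)+q_j$ be admissible in a planar domain $X_j$, and let $G_j$ be a Green operator for $L_j$ that vanishes at the boundary. Let $O\subset X_1\cap X_2$ be a disc in which the coefficients of $L_1$ and $L_2$ agree. Suppose that
$$
G_1F=G_2F\text{ in }O\quad\text{for every }F\in L^2_{comp}(O).
$$
Then there is a gauge transformation $(\Phi,c)$ from $L_1$ to $L_2$ with $\Phi(X_1)=X_2$. Moreover, $\Phi$ is the identity and $c=1$ in every subdomain of $X_1\cap X_2$ that contains $O$ and in which the coefficients agree.
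\end{theorem}

\begin{proof}
Let $\lambda_0,\lambda_1$ be common ellipticity bounds, and fix a disc $O'\Subset O$. By a \emph{pair} we mean $(G_1F,G_2F)$ with $F\in L^2(O')$.

\smallskip
\emph{Step 1. The matched set.}
For $x\in X_j$, let $\ev_j(x)$ be the functional $F\mapsto G_jF(x)$ on $L^2(O')$. If $x\neq y$, then $\ev_j(x)$ and $\ev_j(y)$ are linearly independent. To see this, apply Lemma~\ref{runge} to two small closed discs around $x$ and $y$, to a solution that is positive near one of them and zero near the other, and to a source disc inside $O'$ that avoids both.

Let $M$ be the set of $x\in X_1$ such that
\begin{equation}\label{match}
\ev_1(x)=c\,\ev_2(x')
\end{equation}
for some $x'\in X_2$ and some number $c$ satisfying \eqref{cbound}. The point $x'=\Phi(x)$ and the number $c=c(x)$ are unique, and $\Phi$ is injective.

The set $M$ is closed in $X_1$, and $\Phi$ and $c$ are continuous on it. In fact, let $x_n\in M$ converge to $x\in X_1$. No subsequence of $\Phi(x_n)$ can leave every compact subset of $X_2$, since then $\ev_1(x)=0$. Every limit point of $(\Phi(x_n),c(x_n))$ satisfies \eqref{match}, so there is only one.

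In a subdomain as in the statement, the two members of every pair agree by unique continuation. There $\Phi$ is the identity and $c=1$.

Consider the open set of interior points of $M$ near which $(\Phi,c)$ is a gauge transformation, and let $W$ be its component containing $O$. It is enough to prove that $W=X_1$. The surjectivity of $\Phi$ then follows by exchanging the two indices.

\smallskip
\emph{Step 2. The Green operators correspond in $W$.}
Let $P$ be the operator of Lemma~\ref{gaugelem} for $(\Phi,c)$ in $W$. We claim that
\begin{equation}\label{greenW}
G_1F=PG_2P^*F\text{ in }W\quad\text{for every }F\in H^{-1}_{comp}(W).
\end{equation}
The difference of the two sides is a solution of $L_1$ in $W$. Its pairing with $F'\in L^2(O')$ equals $\langle F,G_1F'-PG_2F'\rangle$, which is zero by \eqref{match}. So the difference vanishes in $O'$, and hence in $W$.

\smallskip
\emph{Step 3. Coordinates at a boundary point.}
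Suppose that there is $p_1\in\partial W\cap X_1$. Then $p_1\in M$, and we put $p_2=\Phi(p_1)$. Since $p_1\notin O$ and $\Phi$ is injective, $p_2\notin O$. Choose a pair $(w_1,w_2)$ with $w_1(p_1)>0$. By \eqref{match}, $w_2(p_2)>0$. Thus $w_j$ is a positive solution in a disc $V_j\subset X_j\setminus\overline{O'}$ centered at $p_j$. By \eqref{match} and \eqref{gauge}, in the part of $W$ near $p_1$ we have
\begin{equation}\label{wrel}
w_1=c\,(w_2\circ\Phi),\qquad\Phi_*(w_1^2\sigma_1)=w_2^2\sigma_2.
\end{equation}
If $p_1$ were isolated in $\partial W$, then $\Phi$ would be quasiconformal in a punctured neighbourhood of $p_1$, hence in a full one, and \eqref{wrel} would give $p_1\in W$. So $\partial W\cap X_1$ has no isolated points.

Choose a pair $(u_1,u_2)$ such that $u_1/w_1$ is not constant in $V_1$. By \eqref{match} and unique continuation, $u_2/w_2$ is not constant in $V_2$. Let $f_j$ be a $w_j^2\sigma_j$-holomorphic map in $V_j$ with real part $u_j/w_j$. Its branch points are isolated. The points of $\partial W\cap X_1$ that lie on the boundary of a disc contained in $W$ are dense in $\partial W\cap X_1$. As $\Phi$ is continuous and injective, we can move $p_1$ slightly along $\partial W$ so that it is such a point and so that $p_j$ is not a branch point of $f_j$, $j=1,2$.

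Subtracting constants and shrinking $V_j$, we may now assume that $f_j$ maps $V_j$ quasiconformally onto a disc $B$, with $f_j(p_j)=0$ its center. Let $D\subset W\cap V_1$ be a disc with $p_1\in\partial D$ and $\Phi(D)\subset V_2$. By \eqref{wrel}, the maps $f_1$ and $f_2\circ\Phi$ are both $w_1^2\sigma_1$-holomorphic in $D$. They have the same real part and the same limit at $p_1$, so
\begin{equation}\label{frel}
f_1=f_2\circ\Phi\quad\text{in }D.
\end{equation}

Set $U=f_1(D)$ and $\hat\sigma_j=(f_j)_*(w_j^2\sigma_j)$. The identity map is $\hat\sigma_j$-holomorphic. This means that $\hat\sigma_j$ fixes the first coordinate vector, so $\hat\sigma_j=\mathrm{diag}(1,\alpha_j)$. Also, $(f_j,w_j)$ is a gauge transformation from $L_j$ in $V_j$ to $A_j=\Div(\hat\sigma_j\nabla\,\cdot\,)$ in $B$. With $P_jv=w_j(v\circ f_j)$, the operator $P_j^{-1}G_j(P_j^*)^{-1}$ is a Green operator for $A_j$. By \eqref{wrel} and \eqref{frel}, we have $\hat\sigma_1=\hat\sigma_2$ in $U$ and $P=P_1P_2^{-1}$ in $D$. In view of \eqref{greenW}, hypothesis \eqref{localhyp} is satisfied.

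\smallskip
\emph{Step 4. Crossing the boundary.}
For every pair $(v_1,v_2)$, the functions $h_j=P_j^{-1}v_j$ are solutions of $A_j$ in $B$ that agree in $U$. By Theorem~\ref{localthm} there is a map $\Theta:B_b\to B_{\varrho/2}$ such that
\begin{equation}\label{Theta}
h_1=h_2\circ\Theta\quad\text{in }B_b,\text{ for all pairs}.
\end{equation}
By Step 1, the functions $h_j$ separate the points of $B$. Therefore \eqref{Theta} determines $\Theta$, which is injective, is the identity on $U\cap B_b$, and is continuous by compactness.

By Lemma~\ref{runge}, any local solution $h$ of $A_2$ is, near each point, a uniform limit of functions $h_2$ coming from pairs. By \eqref{Theta}, $h\circ\Theta$ is a solution of $A_1$. Lemma~\ref{recognition} now shows that
$$
\tilde\Phi=f_2^{-1}\circ\Theta\circ f_1,\qquad\tilde c=w_1/(w_2\circ\tilde\Phi)
$$
is a gauge transformation near $p_1$. It satisfies \eqref{cbound} by Lemma~\ref{gaugelem} and \eqref{match} by \eqref{Theta}. So a neighbourhood of $p_1$ lies in $M$, and there $(\Phi,c)=(\tilde\Phi,\tilde c)$. This gives $p_1\in W$, a contradiction.
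\end{proof}

\begin{rem}\label{conformalrem}
In Theorem~\ref{greenthm}, $\Phi$ and $c$ are determined by $\sigma_1$ and $\sigma_2$ alone. Indeed, if $\Phi$ and $\Phi'$ are quasiconformal and both carry $\sigma_1$ to a scalar multiple of $\sigma_2$, then $\Phi^{-1}\circ\Phi'$ is holomorphic in isothermal coordinates for $\sigma_1$. If it is the identity in $O$, it is the identity everywhere. Then $c$ is fixed by the first equation in \eqref{gauge}.

For the same reason, $\Phi$ is the identity if $\sigma_1$ and $\sigma_2$ are scalar. If $X_1=X_2$ and $\sigma_1=\sigma_2$, then $\Phi$ is the identity and $c=1$, so that $q_1=q_2$.
\end{rem}

Our main result follows.

\begin{theorem}\label{mainthm}
Let $(\sigma_1,\eta_1)$ and $(\sigma_2,\eta_2)$ be measurable media satisfying \eqref{medium}. Let $k>0$ and let $I_{in},I_{out}\subset\SSS^1$ be nonempty open arcs. Suppose that
\begin{equation}\label{data}
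u_\infty(\sigma_1,\eta_1;k,d;\hat x)=u_\infty(\sigma_2,\eta_2;k,d;\hat x)
\quad\text{for all }d\in I_{in},\ \hat x\in I_{out}.
\end{equation}
Then there exist a quasiconformal homeomorphism $\Phi$ of $\R^2$ and a positive continuous function $c\in H^1_{loc}(\R^2)$, with $\Phi(x)=x$ and $c(x)=1$ for $|x|\geq R_0$, such that
\begin{equation}\label{conclusion}
\sigma_2=\Phi_*(c^2\sigma_1),\qquad
\Div(\sigma_1\nabla c)=k^2\big(c^{-1}(\eta_2\circ\Phi)J_\Phi-c\,\eta_1\big).
\end{equation}
Furthermore, the following statements hold.
\begin{enumerate}[\rm(a)]
\item If \eqref{data} holds for two different wavenumbers, then $\Phi$ is bi-Lipschitz and $(\sigma_2,\eta_2)=(\Phi_*\sigma_1,\Phi_*\eta_1)$. If in addition $\sigma_1$ and $\sigma_2$ are scalar, then $\sigma_1=\sigma_2$ and $\eta_1=\eta_2$.
\item If $\sigma_1$ and $\sigma_2$ are scalar and $\eta_1=\eta_2$, then \eqref{data} at one wavenumber implies $\sigma_1=\sigma_2$.
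\item If $\sigma_1=\sigma_2$, then \eqref{data} at one wavenumber implies $\eta_1=\eta_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{farlem}, Theorem~\ref{greenthm} applies with $X_j=\R^2$, $q_j=k^2\eta_j$ and any disc $O$ outside $\overline{B_{R_0}}$. In this case \eqref{gauge} is \eqref{conclusion}.

In case (a), Remark~\ref{conformalrem} shows that the two wavenumbers give the same $\Phi$ and $c$. So both sides of the second equation in \eqref{conclusion} vanish. By unique continuation $c=1$, and then $(\eta_2\circ\Phi)J_\Phi=\eta_1$. The Jacobian of the quasiconformal map $\Phi$ thus lies between $\delta_0/\delta_1$ and $\delta_1/\delta_0$, so $\Phi$ is bi-Lipschitz. If the $\sigma_j$ are scalar, $\Phi$ is the identity.

In case (b), $\Phi$ is the identity, and \eqref{conclusion} becomes
$$
\sigma_2=c^2\sigma_1,\qquad\Div(\sigma_1\nabla(c-1))+k^2\eta_1(1+c^{-1})(c-1)=0.
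$$
Since $c-1$ vanishes outside $B_{R_0}$, unique continuation gives $c=1$. Statement (c) is contained in Remark~\ref{conformalrem}.
\end{proof}

We turn to boundary measurements. Let $\Omega$ be a bounded Lipschitz domain and let $\Gamma\subset\partial\Omega$ be nonempty and open. The \emph{local Cauchy data} of $L$ are the pairs $(u|_{\partial\Omega},\sigma\nabla u\cdot\nu|_\Gamma)$, where $u\in H^1(\Omega)$ is a solution whose trace is supported in $\Gamma$.

\begin{cor}\label{boundarycor}
Let $L_1$ and $L_2$ be admissible in $\Omega$, with $q_1,q_2\in L^p(\Omega)$ for some $p>1$. If they have the same local Cauchy data, then \eqref{gauge} holds for a gauge transformation $(\Phi,c)$ with $\Phi(\Omega)=\Omega$. On an open arc of $\Gamma$, the boundary values of $\Phi$ and $c$ are the identity and $1$. If $\sigma_1=\sigma_2$, then $q_1=q_2$.
\end{cor}

\begin{proof}
Push a small arc $\Gamma'\Subset\Gamma$ outwards to obtain a Lipschitz domain $X\supset\Omega$ such that $\Omega'=X\setminus\overline\Omega$ is connected. Extend both operators to $\Omega'$ by $\Delta+t$. For $t=\rmi$, a solution in $H^1_0(X)$ vanishes in $\Omega'$, hence everywhere. By the analytic Fredholm theorem there is a real $t$ for which both Dirichlet problems in $X$ are uniquely solvable. Their solution operators $G_j$ are Green operators that vanish at the boundary \cite[Chapter~8]{GT}.

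Let $F\in L^2_{comp}(\Omega')$. If we replace $G_1F$ in $\Omega$ by a solution of $L_2$ with the same local Cauchy data, we obtain a function in $H^1_0(X)$ that solves $L_2u=F$. Hence $G_1F=G_2F$ in $\Omega'$. Theorem~\ref{greenthm} gives a gauge transformation that is trivial in $\Omega'$, and so on $\Gamma'$. The last assertion follows from Remark~\ref{conformalrem}.
\end{proof}

Finally we return to the reconstruction method of \cite{DR}. For a medium satisfying \eqref{medium}, let $\varphi_\sigma=z+O(1/z)$ be the principal quasiconformal map for which $(\varphi_\sigma)_*\sigma$ is scalar. We define the \emph{isotropic form} of the medium by
$$
\mathcal I(\sigma,\eta)=\big((\varphi_\sigma)_*\sigma,(\varphi_\sigma)_*\eta\big)
=\big(\sqrt{\det\sigma}\,\mathbb{I},\ \eta/J_{\varphi_\sigma}\big)\circ\varphi_\sigma^{-1}.
$$
If $\sigma$ is scalar, then $\mathcal I(\sigma,\eta)=(\sigma,\eta)$.

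Let $(\sigma_\varepsilon,\eta_\varepsilon)$ be minimizers of the discrete functionals of \cite[Theorem~4.9]{DR} in dimension two, where $\varepsilon$ is now the noise level and $(\sigma_0,\eta_0)$ is the true medium. That theorem shows that they are precompact in $L^1(B_{R_0})$, and that every limit point as $\varepsilon\to0^+$ satisfies \eqref{medium} and has the same far-field pattern as $(\sigma_0,\eta_0)$ on the limit set of measurements.

\begin{cor}\label{schemecor}
Suppose that the limit set of measurements contains two wavenumbers and all incident and outgoing directions. Then
$$
\lim_{\varepsilon\to0^+}\mathcal I(\sigma_\varepsilon,\eta_\varepsilon)=\mathcal I(\sigma_0,\eta_0)\quad\text{in }L^1_{loc}(\R^2).
$$
In particular, if the true medium is isotropic, the limit is $(\sigma_0,\eta_0)$.
\end{cor}

\begin{proof}
By Theorem~\ref{mainthm}(a), every limit point has the form $(\sigma,\eta)=(\Phi_*\sigma_0,\Phi_*\eta_0)$, where $\Phi$ is the identity near infinity. Then $\varphi_\sigma\circ\Phi=\varphi_{\sigma_0}$, so $\mathcal I(\sigma,\eta)=\mathcal I(\sigma_0,\eta_0)$.

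It remains to check that $\mathcal I$ is continuous. If $(\sigma_n,\eta_n)\to(\sigma,\eta)$ in $L^1(B_{R_0})$, then $\varphi_{\sigma_n}\to\varphi_\sigma$ in $W^{1,s}_{loc}$ by (Q4). Hence $\sqrt{\det\sigma_n}$ and $\eta_n/J_{\varphi_{\sigma_n}}$ converge locally in measure. By Lusin's theorem and (Q4), so do their compositions with $\varphi_{\sigma_n}^{-1}$. These compositions are bounded in $L^{s/2}_{loc}$, so they converge in $L^1_{loc}$.
\end{proof}

We close with an example showing that the conclusion at one wavenumber cannot be improved, and with a remark on what is left open.

\begin{exam}
Let $c$ be a smooth function, not identically $1$, such that $c-1$ is supported in $B_{R_0}$ and is small in $C^2$. Set
$$
\sigma=c^2\mathbb{I},\qquad\eta=c^2+k^{-2}c\,\Delta c.
$$
Then $c^{-1}e^{\rmi kd\cdot x}$ solves \eqref{direct} for every $d$, so this isotropic medium does not scatter at the wavenumber $k$. The function $c$ in \eqref{conclusion} and the second wavenumber in Theorem~\ref{mainthm}(a) are therefore necessary.
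\end{exam}

\begin{rem}
Our argument requires real coefficients and dimension two, and it gives no rate of convergence in Corollary~\ref{schemecor}. It does not treat absorbing media, nor the Lipschitz anisotropic class that \cite{DR} considers in higher dimensions. In three dimensions, a counterexample to uniqueness for bounded measurable scalar conductivities at zero frequency is given in \cite{OAI2}.
\end{rem}

\end{document}
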